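\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lemmaalph}{Lemma}
\renewcommand{\thelemmaalph}{\Alph{lemmaalph}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb{R}}
\def\la{\lambda}
\def\e{\varepsilon}
\def\grad{\nabla}
\def\cN{\mathcal{N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[The Weyl--Berry problem on arbitrary domains]{The Weyl--Berry problem on arbitrary domains: exact remainders, mean distance and second terms}
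\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
First, we determine the exact order of the remainder in Weyl's law for the Dirichlet Laplacian on every open set of finite measure in $\R^N$, $N\geq2$. It is the size of a capacitary boundary layer, with constants depending only on $N$, and it dominates a truncation of Davies' mean distance weight. Second, we prove that for $N-1<D<N$ the eigenvalue counting function has a second term of order $\la^{D/2}$ if and only if the heat trace has one. Again nothing is assumed about the boundary. Finally, we deduce the two-term law conjectured by Lapidus for nonlattice self-similar drums, and a periodic second term for lattice drums such as the von Koch snowflake.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the remainder in Weyl's law on domains with no boundary regularity. Throughout, $N\geq2$ and $\Omega\subset\R^N$ is a nonempty open set of finite measure. Let $H$ be minus the Dirichlet Laplacian on $\Omega$, with eigenvalues $\la_j$ and real orthonormal eigenfunctions $\varphi_j$. Put $\cN(\la)=\#\{j:\la_j<\la\}$ and $L_N=(2\pi)^{-N}|B(0,1)|$. The remainders for the counting function and for the heat trace are
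\[
 \delta(\la)=L_N|\Omega|\la^{N/2}-\cN(\la),\qquad
 \Theta(\tau)=\frac{|\Omega|}{(4\pi\tau)^{N/2}}-\Tr e^{-\tau H}.
\]
They are related by
\begin{equation}\label{eq:laplace}
 \Theta(\tau)=\tau\int_0^\infty e^{-\tau\la}\delta(\la)\,d\la .
\end{equation}

Our starting point is the work of Flynn, Lam and Lu \cite{FLL}, who compute the deficit in a sharp inequality and read geometric information from it. On arbitrary domains they do this for Davies' inequality \cite{D}
\[
 \int_\Omega|\grad u|^2dx\geq\frac N4\int_\Omega\Big(\int_{S^{N-1}}\rho_\nu(x)^{-2}d\sigma(\nu)\Big)|u|^2dx,
\]
where $\rho_\nu(x)=\inf\{|t|:x+t\nu\notin\Omega\}$ and $\sigma$ is the normalized measure on the sphere. They obtain an improved lower bound for $\la_1$. The same inequality yields bounds for $\cN$ \cite{FrLo,FrL1}. All these bounds are one-sided, and those for $\cN$ do not have the sharp constant $L_N$. For the whole spectrum the natural deficit is $\delta$. To say which geometric quantity governs $\delta$ on an irregular domain, and when $\delta$ has an asymptotic law, is the Weyl--Berry problem \cite{Berry,La1}.

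The quantity that answers the first question is the \emph{capacitary boundary layer}
\begin{equation}\label{eq:K}
 K(\la)=\inf_{\psi\in H_0^1(\Omega)}\int_\Omega\big(\la^{-1}|\grad\psi|^2+|1-\psi|^2\big)dx .
\end{equation}
Within a factor $2$, $K(1/\tau)$ equals the heat loss $E(\tau)=\int_\Omega(1-e^{-\tau H}1)\,dx$. We write $a\asymp b$ if $a/b$ lies between two positive constants depending only on $N$. There are four main results.

\begin{theoremintro}[Theorem \ref{thm:order}; Corollary \ref{cor:order}]\label{thm:1}
There are $c,C>0$, depending only on $N$, such that for every $\Omega$ and every $\la>0$
\[
 |\delta(\la)|\leq C\la^{N/2}K(\la),\qquad \frac1\la\int_0^\la\delta(\mu)\,d\mu\geq c\la^{N/2}K(\la).
\]
In particular,
\[
 \sup_{\mu\leq\la}|\delta(\mu)|\asymp\Theta(1/\la)\asymp\la^{N/2}K(\la)\asymp\la^{N/2}E(1/\la).
\]
\end{theoremintro}

The second theorem relates the remainder to the mean distance and to the distance $d_\Omega=\dist(\cdot,\partial\Omega)$. We call $\Omega$ weakly mean convex if $-\Delta d_\Omega\geq0$ in the sense of distributions. For $C^2$ domains this is the usual notion \cite{LLL}.

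\begin{theoremintro}[Theorem \ref{thm:mean}]\label{thm:2}
For every $\Omega$ and $\la>0$,
\[
 \sum_j(\la-\la_j)_+\leq\frac{2L_N}{N+2}|\Omega|\la^{1+N/2}-c\la^{N/2}\int_\Omega\int_{S^{N-1}}\min\{\la,\rho_\nu(x)^{-2}\}\,d\sigma(\nu)\,dx ,
\]
where $c=c(N)>0$. If $\Omega$ is weakly mean convex, then
\[
 \sup_{\mu\leq\la}|\delta(\mu)|\asymp\la^{N/2}\,|\{x\in\Omega:d_\Omega(x)<\la^{-1/2}\}|.
\]
\end{theoremintro}

We turn to the second question. General Tauberian theorems cannot transfer a second term of power order from the heat trace to the counting function. For Dirichlet Laplacians the transfer nevertheless holds in the whole fractal range.

\begin{theoremintro}[Theorem \ref{thm:second}]\label{thm:3}
Let $N-1<D<N$ and $A\in\R$. For every $\Omega$ the following are equivalent:
\begin{align*}
 \cN(\la)&=L_N|\Omega|\la^{N/2}-A\la^{D/2}+o(\la^{D/2}),&&\la\to\infty;\\
 \Tr e^{-\tau H}&=|\Omega|(4\pi\tau)^{-N/2}-A\,\Gamma(1+\tfrac D2)\tau^{-D/2}+o(\tau^{-D/2}),&&\tau\to0 .
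\end{align*}
\end{theoremintro}

The last theorem concerns self-similar drums, which are defined in Section \ref{sec:drums}. They include the von Koch snowflakes.

\begin{theoremintro}[Theorem \ref{thm:drums}]\label{thm:4}
Let $\Omega$ be a self-similar drum of dimension $D\in(N-1,N)$. In the nonlattice case there is $A>0$ with
\[
 \cN(\la)=L_N|\Omega|\la^{N/2}-A\la^{D/2}+o(\la^{D/2}).
\]
In the lattice case there is a bounded $T$-periodic function $G$, with positive mean and at most countably many discontinuities, such that $\la^{-D/2}\delta(\la)\to G(s)$ whenever $\la\to\infty$ and $\log\la$ tends modulo $T$ to a continuity point $s$ of $G$.
\end{theoremintro}

\medskip

We now compare these theorems with earlier work. Known results carry Latin letters.

\begin{theoremalph}[Courant \cite{Co}; Lapidus \cite{La1}]\label{thm:A}
Let $\Omega$ be bounded and suppose $|\{x\in\Omega:d_\Omega(x)<\e\}|=O(\e^{N-D})$. Then $\delta(\la)=O(\la^{D/2})$ if $N-1<D<N$, and $\delta(\la)=O(\la^{D/2}\log\la)$ if $D=N-1$.
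\end{theoremalph}

Seeley \cite{Se} removed the logarithm for smooth domains, and \cite{Iv} surveys the later refinements. It is present in the bounds for rough domains in \cite{NS,FrL2,JL}. For rectifiable Jordan domains in the plane, Baur \cite{Ba} has recently given an exact formula for $\delta$. Berry \cite{Berry} proposed that the Hausdorff dimension of $\partial\Omega$ governs $\delta$. Brossard and Carmona \cite{BC} disproved this and proposed the Minkowski dimension. Two-sided bounds in Minkowski terms hold for the heat trace and the heat loss under capacity density conditions \cite{BC,vdB}. They cannot hold in general, since removing a closed polar set does not change the spectrum. The role of capacity was brought out for special domains by Molchanov and Vainberg \cite{MV}, and for $\la_1$ on arbitrary domains by Maz'ya and Shubin \cite{MS}. Theorem \ref{thm:1} replaces the sufficient condition in Theorem \ref{thm:A} by a necessary and sufficient one.

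\begin{theoremalph}[Berezin \cite{Be}; Li and Yau \cite{LY}]
For every $\Omega$ and $\la>0$, one has $\int_0^\la\delta(\mu)\,d\mu\geq0$.
\end{theoremalph}

Geisinger, Laptev and Weidl \cite{GLW} found remainders involving the distances $\rho_\nu$ for Riesz means of order at least $3/2$. Frank, Larson and Pfeiffer \cite{FLP} found an exponentially small remainder at order $1$ on arbitrary domains. Theorem \ref{thm:1} gives the true size of the remainder. P\'olya's conjecture is the stronger statement $\delta\geq0$. Tang and Wang \cite{TW} have proved it for bounded simply connected planar domains.

Lapidus \cite{La2} conjectured that a drum with self-similar boundary has a second term $-A\la^{D/2}$ in the nonlattice case and $-G(\log\la)\la^{D/2}$, with $G$ periodic, in the lattice case. Such laws were known for sets made of separated or nearly separated pieces \cite{FV,LP1,LP2,LV,MV}. For the triadic snowflake, Fleckinger, Levitin and Vassiliev \cite{FLV} settled the corresponding question for the heat equation. We know of no earlier two-term law for the counting function of a snowflake. Theorem \ref{thm:4} proves the nonlattice conjecture for the drums of Section \ref{sec:drums}. In the lattice case our result is partial: we construct $G$, but we do not prove that it is continuous, nonconstant or everywhere positive.

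\medskip

The following consequences are not stated in the four theorems.
\begin{enumerate}[(i)]
\item For any $D>0$, $\delta(\la)=O(\la^{D/2})$ if and only if $E(\tau)=O(\tau^{(N-D)/2})$. For $D=N-1$ this forces $\Omega$ to have finite perimeter, by Lemma \ref{lem:K}.
\item The spectrum determines the heat loss at all times, up to a factor depending only on $N$.
\item On every $\Omega$, P\'olya's inequality holds on a fixed positive proportion of every interval $(0,\la)$; see Corollary \ref{cor:order}.
\end{enumerate}

\medskip

Section \ref{sec:prelim} contains facts about $K$, some trace estimates and three classical lemmas. The main results are proved in Section \ref{sec:main}. Subsection \ref{sec:1d} gives two one-dimensional counting inequalities, which Subsection \ref{sec:domains} applies to slices of $\Omega$ to prove Theorem \ref{thm:1}. Theorems \ref{thm:2}, \ref{thm:3} and \ref{thm:4} are proved in Subsections \ref{sec:mean}, \ref{sec:second} and \ref{sec:drums}.

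\section{Preliminaries}\label{sec:prelim}

We write $\chi=1_\Omega$ and $\hat f(\xi)=\int fe^{-i\xi\cdot x}dx$, and extend functions on $\Omega$ by zero. The $L^2$ norm is $\|\cdot\|$. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $N$.

\subsection{The Capacitary Boundary Layer}

By truncation and mollification, the infimum in \eqref{eq:K} may be taken over $\psi\in C_0^\infty(\Omega)$ with $0\leq\psi\leq1$. Under dilations,
\begin{equation}\label{eq:scaling}
 \delta_{r\Omega}(\la)=\delta_\Omega(r^2\la),\qquad K_{r\Omega}(\la)=r^NK_\Omega(r^2\la),\qquad\Theta_{r\Omega}(\tau)=\Theta_\Omega(\tau/r^2).
\end{equation}

\begin{lemma}\label{lem:K}
The function $K$ is nonincreasing, $\la K(\la)$ is nondecreasing and $0<K\leq|\Omega|$. Moreover,
\[
 K(1/\tau)\leq E(\tau)\leq2K(1/\tau),\qquad\|\chi(\cdot+h)-\chi\|_{L^1}\leq6K(|h|^{-2}).
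\]
\end{lemma}

\begin{proof}
Put $a_j=\int\varphi_j$. Minimizing in the eigenbasis gives $K(\la)=\sum a_j^2\la_j/(\la_j+\la)$, while $E(\tau)=\sum a_j^2(1-e^{-\tau\la_j})$. This proves all claims but the last. For $\psi\in H_0^1(\Omega)$,
\[
 \|\chi(\cdot+h)-\chi\|_{L^1}=\|\chi(\cdot+h)-\chi\|^2\leq6\|\chi-\psi\|^2+3|h|^2\|\grad\psi\|^2.\qedhere
\]
\end{proof}

For an indicator function, high frequencies control low ones. The subadditivity argument below is in the spirit of Kindler, Kirshner and O'Donnell \cite{KKO}.

\begin{lemma}\label{lem:boolean}
$\displaystyle\int_{|\eta|\leq2}|\eta|^2|\hat\chi|^2d\eta\leq C\int_{|\eta|>2}|\hat\chi|^2d\eta$.
\end{lemma}

\begin{proof}
The function $g(h)=\|\chi(\cdot+h)-\chi\|^2$ is also an $L^1$ norm, so $g(2h)\leq2g(h)$. Put $S=\sin(h\cdot\eta/2)$. By Plancherel's theorem this inequality reads $\int4S^2(1-S^2)|\hat\chi|^2\leq2\int S^2|\hat\chi|^2$, that is,
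\[
 \int(S^2-2S^4)|\hat\chi|^2d\eta\leq0 .
\]
Take $h=e_j/2$. For $|\eta|\leq2$ we have $S^2\leq1/4$, so $S^2-2S^4\geq c\eta_j^2$. Elsewhere $S^2-2S^4\geq-1$. Now sum over $j$.
\end{proof}

\subsection{Trace Estimates on Hyperplanes}\label{sec:trace}

Write $x=(t,z)\in\R\times\R^n$ with $n=N-1$, and let $p=-i\grad_z$. On $L^2(\R^n)$ let $\Pi$, $\Pi_1$, $\Pi_2$ be the projections onto $|p|<1$, $1\leq|p|<2$ and $|p|\geq2$. Put
\[
 \Pi^\perp=1-\Pi,\qquad\kappa=|1-p^2|^{1/2},\qquad k^a=\kappa^a\Pi\quad(a\in\R).
\]
If $a,b\in L^2(\R^n)$ and $g\in L^1(\R^n)$, then $a(p)gb(p)$ is a product of two Hilbert--Schmidt operators, and
\begin{equation}\label{eq:agb}
 \|a(p)gb(p)\|_1\leq\frac{\|a\|\,\|g\|_{L^1}\|b\|}{(2\pi)^n},\qquad\Tr a(p)gb(p)=\frac1{(2\pi)^n}\int g\int ab .
\end{equation}
The powers $\kappa^a$ with $a>-1$ are locally square integrable.

Let $\theta\in L^1(\R^N)$ with $0\leq\theta\leq1$. For each $t$ we regard $\theta(t,\cdot)$ as a multiplication operator, still written $\theta$. By \eqref{eq:agb},
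\begin{equation}\label{eq:weyl}
 \frac1\pi\int_\R\Tr k^{1/2}\theta k^{1/2}\,dt=L_N\int_{\R^N}\theta\,dx .
\end{equation}
Define the $t$-dependent operators
\[
 T_1=\re\big(k^{-1/2}\theta k^{3/2}\big)-k^{1/2}\theta k^{1/2},\qquad T_2=\kappa^{-1/2}\Pi_1\theta k^{3/2},\qquad T_3=\Pi^\perp\theta k^{1/2}.
\]
Put $\omega(\theta)=\sup_{|h|\leq1}\|\theta(\cdot+h)-\theta\|_{L^1(\R^N)}$. For all $h$ the triangle inequality gives
\begin{equation}\label{eq:omega}
 \|\theta(\cdot+h)-\theta\|^2\leq\|\theta(\cdot+h)-\theta\|_{L^1}\leq(1+|h|)\,\omega(\theta).
\end{equation}

\begin{lemma}\label{lem:trace}
$\displaystyle\int_\R\big(\|T_1\|_1+\|T_2\|_1+\|T_3\|_2^2\big)dt\leq C\omega(\theta)$.
\end{lemma}

\begin{proof}
Here hats and convolutions refer to $z$ only. Let $s=\log(\kappa(\xi)/\kappa(\eta))$. The Fourier kernels of $T_1$ and $T_2$ have the form
\begin{equation}\label{eq:kernel}
 (2\pi)^{-n}\,\hat\theta(t,\xi-\eta)\,(|\xi|^2-|\eta|^2)\,\frac{m(s)}{\sqrt{\kappa(\xi)\kappa(\eta)}} .
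\end{equation}
For $T_1$ the range is $|\xi|,|\eta|<1$ and $m(s)=-\frac12\tanh(s/2)$. For $T_2$ the range is $|\eta|<1\leq|\xi|<2$ and $m(s)=(1+e^{2s})^{-1}$.

Fix a Schwartz function $\phi$ on $\R^n$ with $\hat\phi=1$ on $B(0,3)$. In these ranges
\[
 \hat\theta(t,\xi-\eta)(|\xi|^2-|\eta|^2)=-i\sum_{j}(\xi_j+\eta_j)\,(\partial_j\phi*\theta)^{\wedge}(t,\xi-\eta).
\]
In both cases $m(s)/\cosh(s/4)$ is a Schwartz function. By Fourier inversion, the last factor of \eqref{eq:kernel} is therefore a superposition, with integrable weight in $\zeta\in\R$, of the products
\[
 \kappa(\xi)^{-\frac12\pm\frac14+i\zeta}\,\kappa(\eta)^{-\frac12\mp\frac14-i\zeta}.
\]
Each factor is bounded in $L^2(B(0,2))$ uniformly in $\zeta$. Hence \eqref{eq:agb} gives $\|T_1\|_1+\|T_2\|_1\leq C\|\grad\phi*\theta(t,\cdot)\|_{L^1}$. Since $\int\grad\phi=0$, the integral of the right side over $t$ is at most $C\omega(\theta)$ by \eqref{eq:omega}.

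Next, $\|T_3\|_2^2=(2\pi)^{-2n}\int|\hat\theta(t,q)|^2w(q)\,dq$, where
\[
 w(q)=\int_{|\eta|<1\leq|\eta+q|}\kappa(\eta)\,d\eta\leq C\min\{1,|q|^{3/2}\}\leq C\int_{\R^n}\frac{|e^{iq\cdot h}-1|^2}{(1+|h|)^{n+3/2}}\,dh .
\]
Plancherel's theorem and \eqref{eq:omega} finish the proof.
\end{proof}

\subsection{Classical Lemmas}

\begin{lemmaalph}[Wiener; see {\cite[Chapter 9]{Ru}}]\label{lem:wiener}
Suppose the Fourier transform of $\gamma\in L^1(\R)$ has no zero. If $G\in L^\infty(\R)$ and $\int\gamma(v)G(s+v)\,dv=0$ for all $s$, then $G=0$ almost everywhere.
\end{lemmaalph}

\begin{lemmaalph}[Renewal theorem; see \cite{LV}]\label{lem:renewal}
Let $w_1,\dots,w_m>0$ have sum $1$, and let $\ell_1,\dots,\ell_m>0$. Let $h:\R\to\R$ be continuous with $h(-\infty)=0$, and suppose that
\[
 h(s)-\sum w_ih(s-\ell_i)=O(e^{-\e|s|})\quad\text{as }|s|\to\infty
\]
for some $\e>0$. If the $\ell_i$ generate a dense subgroup of $\R$, then $h$ has a finite limit at $+\infty$. If they generate $T\mathbb Z$, then $h(s)-q(s)\to0$ as $s\to+\infty$ for some bounded $T$-periodic function $q$.
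\end{lemmaalph}

The last lemma is Kac's principle of not feeling the boundary. It follows from the Feynman--Kac formula and the reflection principle for the Brownian bridge. Here $p_V$ is the Dirichlet heat kernel of $V$.

\begin{lemmaalph}\label{lem:kac}
If $B(x,\rho)\cap V\subset V'\subset V$, with $V'$ and $V$ open and $x\in V'$, then
\[
 0\leq p_V(\tau,x,x)-p_{V'}(\tau,x,x)\leq2N(4\pi\tau)^{-N/2}e^{-\rho^2/(N\tau)}.
\]
\end{lemmaalph}

\section{Main Results and Proofs}\label{sec:main}

\subsection{One-Dimensional Counting Inequalities}\label{sec:1d}

On an interval, the Weyl term bounds the Dirichlet counting function from above and the Neumann one from below. We need vector-valued versions of these facts which involve no derivatives of the coefficients. Both proofs follow the phase of a determinant, as in the matrix Pr\"ufer method \cite[Chapter 10]{At}. The first statement is related to the weak type bounds for Volterra operators in \cite{GK}. Eigenphases also underlie the planar formula of \cite{Ba}. Let $I=[0,t_1]$.

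\begin{proposition}\label{prop:upper}
Let $J(t):\mathfrak h'\to\mathfrak h$ be a measurable family of operators between complex separable Hilbert spaces, with $\int_I\|J\|_2^2dt<\infty$. Consider pairs $y\in C(I;\mathfrak h)$, $f\in L^2(I;\mathfrak h')$ with $y'=Jf$ and $y(0)=y(t_1)=0$. If
\[
 \int_I\big(\|f\|^2-\|J^*y\|^2\big)dt
\]
is negative definite on an $m$-dimensional space of such pairs, then $m\leq\frac1\pi\int_I\|J\|_2^2\,dt$.
\end{proposition}

\begin{proof}
A basis of the space gives maps $Y(t):\mathbb C^m\to\mathfrak h$ and $F(t):\mathbb C^m\to\mathfrak h'$ with $Y'=JF$. Put $W=J^*Y$ and, for $\e>0$, define the $m\times m$ matrix
\[
 P(t)=\e+i\e^2+\int_0^t(F^*F-W^*W)+iY(t)^*Y(t).
\]
Then $\im P>0$, so the eigenvalues of $P$ have arguments in $(0,\pi)$. Let $\Phi(t)$ be the sum of these arguments. Then $\Phi'=\im\Tr P^{-1}P'$. By hypothesis, $\Phi(t_1)-\Phi(0)\to\pi m$ as $\e\to0$.

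Since $(Y^*Y)'=F^*W+W^*F$, we have $P'=(F-iW)^*(F+iW)$. Let $\Xi=P^{-1}(F-iW)^*$, so that $F+iW=\Xi^*P^*+2iJ^*Y$. Then
\[
 \Phi'=\im\Tr\big(\Xi^*P^*\Xi+2iJ^*Y\Xi\big)\leq-\|Y\Xi\|_2^2+2\|J\|_2\|Y\Xi\|_2\leq\|J\|_2^2 .
\]
Integrate over $I$ and let $\e\to0$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $A$ be a positive definite $m\times m$ matrix, and let $V(t)\leq A$ be Hermitian and continuous in $t$. Then the form
\[
 \int_I\big(\gen{y',A^{-1}y'}-\gen{y,Vy}\big)dt
\]
is negative definite on a subspace of $H^1(I;\mathbb C^m)$ of dimension at least $\frac1\pi\int_I\Tr V\,dt$.
\end{proposition}

\begin{proof}
Fix $0<\e<s_0$ with $V<s_0$ on $I$. For $s\in[\e,s_0]$ let the matrices $Y,Z$ solve
\[
 Y'=AZ,\qquad Z'=-(V-s)Y,\qquad Y(0)=1,\qquad Z(0)=0 .
\]
The multiplicity of $-s$ as an eigenvalue of the form is $\dim\ker Z(t_1)$.

The matrix $Y^*Z$ is Hermitian, so $(Y\pm iZ)^*(Y\pm iZ)=M$, where $M=Y^*Y+Z^*Z>0$. Hence $(Y\pm iZ)M^{-1}(Y\pm iZ)^*=1$. It follows that $ZM^{-1}Y^*$ is Hermitian and $YM^{-1}Y^*+ZM^{-1}Z^*=1$. The matrix $U=(Y-iZ)(Y+iZ)^{-1}$ is unitary, and $\dim\ker(U-1)=\dim\ker Z$. Using these identities and $A\geq V-s$, we get
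\begin{equation}\label{eq:prufer}
 \partial_t\arg\det U=2\Tr M^{-1}\big(Z^*AZ+Y^*(V-s)Y\big)\geq2\Tr(V-s).
\end{equation}

On $I\times[\e,s_0]$ take the continuous branch of $\arg\det U$ that vanishes at $t=0$. Write the eigenvalues of $U$ as $e^{i\alpha_j}$, with $\alpha_1\leq\dots\leq\alpha_m\leq\alpha_1+2\pi$ and $\sum\alpha_j=\arg\det U$. This determines continuous functions $\alpha_j(t,s)$.

For $s=s_0$ we have $(Y^*Z)'>0$, so $Z$ is invertible for $t>0$. Also $U=1+2it(V(0)-s_0)+o(t)$. Thus $\alpha_j(t_1,s_0)\in(-2\pi,0)$. As $s$ decreases to $\e$, the function $\alpha_j(t_1,s)$ therefore meets $2\pi\mathbb Z$ at least $\alpha_j(t_1,\e)/2\pi$ times. By \eqref{eq:prufer}, the form has at least $\frac1\pi\int_I\Tr(V-\e)\,dt$ negative eigenvalues. Let $\e\to0$.
\end{proof}

\subsection{The Weyl Remainder for Domains}\label{sec:domains}

We view a function on $\Omega$ as a function of $t$ with values in $L^2(\R^n)$, as in the lifting argument of Laptev and Weidl \cite{LW}. Unlike them, we do not diagonalize the slices. We compare every slice with the fixed operator $k$, and this is why no boundary regularity is needed.

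\begin{theorem}\label{thm:order}
For every $\Omega$ and $\la>0$,
\begin{align}
 |\delta(\la)|&\leq C\la^{N/2}K(\la),\label{eq:pointwise}\\
 \int_0^\la\delta(\mu)\,d\mu&\geq c\la^{1+N/2}K(\la).\label{eq:average}
\end{align}
\end{theorem}

\begin{proof}
By \eqref{eq:scaling} we may take $\la=1$. Let $Q(u)=\int(|\grad u|^2-|u|^2)\,dx$. Then $\cN(1)$ is the largest dimension of a subspace of $H_0^1(\Omega)$, or of $C_0^\infty(\Omega)$, on which $Q$ is negative definite. In Steps 1 and 2, norms under a $dt$ integral are those of $L^2(\R^n)$, and a prime denotes $\partial_t$.

\medskip
\emph{Step 1: $\cN(1)\leq L_N|\Omega|+CK(1)$.}
Take $\theta=\chi$ in Section \ref{sec:trace}. Let $\mathcal U\subset C_0^\infty(\Omega)$ be a negative subspace of dimension $\cN(1)$. For $u\in\mathcal U$ put $y=k^{1/2}u$, $u_1=\Pi_1u$ and $u_2=\Pi_2u$. Then
\begin{equation}\label{eq:Q}
 Q(u)=\int\big(\|u'\|^2+\|\kappa u_1\|^2+\|\kappa u_2\|^2-\|ku\|^2\big)dt .
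\end{equation}
Since $u=\chi u$, for each $t$ we have
\begin{align*}
 \|ku\|^2&=\re\gen{u,\chi k^2u}\\
 &=\|\chi k^{1/2}y\|^2+\gen{y,T_1y}+\re\gen{\kappa^{1/2}u_1,T_2y}+\re\gen{u_2,T_3ky}.
\end{align*}
Put $B=|T_1|+|T_2|+kT_3^*T_3k$. The polar decomposition of $T_2$ and the bound $\|u_2\|\leq\|\kappa u_2\|$ give
\begin{equation}\label{eq:ku}
 \|ku\|^2\leq\|\chi k^{1/2}y\|^2+\gen{y,By}+\tfrac12\big\||T_2^*|^{1/2}\kappa^{1/2}u_1\big\|^2+\|\kappa u_2\|^2 .
\end{equation}

We remove the third term by passing to a subspace. On $L^2(\R;\operatorname{Ran}\Pi_1)$ consider
\[
 S=|T_2^*|^{1/2}\kappa^{1/2}(-\partial_t^2+\kappa^2)^{-1/2}.
\]
Since $\int_\R\kappa(\zeta^2+\kappa^2)^{-1}d\zeta=\pi$, we have $\|S\|_2^2=\frac12\int\|T_2\|_1dt\leq C\omega(\chi)$. At most $\|S\|_2^2$ singular values of $S$ exceed $1$. Apply this to the functions $(-\partial_t^2+\kappa^2)^{1/2}u_1$. We obtain a subspace $\mathcal U_0\subset\mathcal U$ of codimension at most $C\omega(\chi)$ on which
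\[
 \int\big\||T_2^*|^{1/2}\kappa^{1/2}u_1\big\|^2dt\leq\int\big(\|u_1'\|^2+\|\kappa u_1\|^2\big)dt .
\]
By \eqref{eq:Q} and \eqref{eq:ku}, every $u\in\mathcal U_0$ satisfies
\begin{equation}\label{eq:Qlower}
 Q(u)\geq\int\Big(\|\Pi u'\|^2+\tfrac12\|\Pi^\perp u'\|^2-\|\chi k^{1/2}y\|^2-\gen{y,By}\Big)dt .
\end{equation}

Define $J(t):L^2(\R^n)\oplus L^2(\R^n)\to L^2(\R^n)$ and $f$ by
\[
 J(a,b)=k^{1/2}\chi(\Pi+\sqrt2\,\Pi^\perp)a+B^{1/2}b,\qquad f=\big((\Pi+2^{-1/2}\Pi^\perp)u',\,0\big).
\]
Since $u'=\chi u'$, we have $y'=Jf$. Moreover
\[
 JJ^*=k^{1/2}\chi k^{1/2}+T_3^*T_3+B .
\]
Thus \eqref{eq:Qlower} gives $Q(u)\geq\int(\|f\|^2-\|J^*y\|^2)\,dt$. Apply Proposition \ref{prop:upper} on an interval outside which all $u\in\mathcal U$ vanish. With \eqref{eq:weyl} and Lemma \ref{lem:trace}, it yields $\dim\mathcal U_0\leq L_N|\Omega|+C\omega(\chi)$. Finally, $\omega(\chi)\leq6K(1)$ by Lemma \ref{lem:K}.

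\medskip
\emph{Step 2: $\cN(1)\geq L_N|\Omega|-CK(1)$.}
Choose $\psi\in C_0^\infty(\Omega)$ with $0\leq\psi\leq1$ and $\int_\Omega(|\grad\psi|^2+|1-\psi|^2)\leq2K(1)$. Put $\alpha=\pi\psi/2$, $g=\sin\alpha$ and $\theta=g^2$. Since $\cos\alpha\leq\frac\pi2(1-\psi)$,
\begin{equation}\label{eq:theta}
 |\Omega|-\int\theta\leq CK(1),\qquad\omega(\theta)\leq\|\grad\theta\|_{L^1}\leq C\int(1-\psi)|\grad\psi|\leq CK(1).
\end{equation}
Let $I$ be a compact interval whose interior contains the projection of the support of $\psi$ onto the $t$-axis.

Fix $\e>0$. Choose finitely many disjoint closed cubes in $\{|\xi|<1\}\subset\R^n$, on each of which $\max\kappa\leq(1+\e)\min\kappa$. Let $X\subset L^2(\R^n)$ be the span of the inverse Fourier transforms of their indicators, and let $P_X$ be the projection onto $X$. The compressions of $k$ and $k^{-1}$ to $X$ are diagonal in this basis. Hence $A=(P_Xk^{-1}|_X)^{-1}$ satisfies $P_Xk|_X\leq(1+\e)A$.

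For $y\in H^1(I;X)$ put $v=k^{-1/2}y$ and $u=gv\in H_0^1(\Omega)$. By the Cauchy--Schwarz inequality, $|u'|^2\leq|v'|^2+|\alpha'|^2|v|^2$ pointwise. For each $t$, integration by parts in $z$ gives
\[
 \|\grad_zu\|^2-\|u\|^2=-\re\gen{v,\theta k^2v}+\int|\grad_zg|^2|v|^2dz .
\]
With $B=|T_1|+k^{-1/2}|\grad\alpha|^2k^{-1/2}$ we conclude that
\[
 Q(u)\leq\int_I\big(\gen{y',A^{-1}y'}-\gen{y,Vy}\big)dt,\qquad V=P_X\Big(\frac{k^{1/2}\theta k^{1/2}}{1+\e}-B\Big)\Big|_X .
\]
Here $V$ is continuous in $t$, and $V\leq A$ because $\theta\leq1$. Proposition \ref{prop:lower} gives
\[
 \pi\cN(1)\geq\frac1{1+\e}\int\Tr P_Xk^{1/2}\theta k^{1/2}P_X\,dt-\int\Tr B\,dt .
\]
By Lemma \ref{lem:trace}, \eqref{eq:agb} and \eqref{eq:theta}, the last integral is at most $CK(1)$. Let the cubes shrink and fill the unit ball in measure, so that $P_X\to\Pi$ strongly, and then let $\e\to0$. The claim follows from \eqref{eq:weyl} and \eqref{eq:theta}. This proves \eqref{eq:pointwise}.

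\medskip
\emph{Step 3: proof of \eqref{eq:average}.}
Now $\xi\in\R^N$. Let $R=\int_0^1\delta$. Let $P$ be the projection in $L^2(\R^N)$ onto the span of the $\varphi_j$ with $\la_j<1$. Put $e_\xi=\chi e^{i\xi\cdot x}$ and $b=(-\Delta-1)_+^{1/2}$ on $\R^N$. Since $\|Pe_\xi\|^2=\sum_{\la_j<1}|\hat\varphi_j(\xi)|^2$, Plancherel's theorem gives
\[
 (2\pi)^N\sum_j(1-\la_j)_+=\int(1-|\xi|^2)\|Pe_\xi\|^2d\xi .
\]
Subtracting this from $|\Omega|\int(1-|\xi|^2)_+d\xi$ gives the remainder identity behind Berezin's inequality (compare \cite{FLP}):
\[
 (2\pi)^NR=\int(1-|\xi|^2)_+\|e_\xi-Pe_\xi\|^2d\xi+\int(|\xi|^2-1)_+\|Pe_\xi\|^2d\xi .
\]
The last integral equals $(2\pi)^N\|bP\|_2^2$, and hence also $\int\|bPe_\xi\|^2d\xi$. So there is a $\xi$ with $|\xi|<1/2$ and
\[
 \|e_\xi-Pe_\xi\|^2+\|bPe_\xi\|^2\leq CR .
\]
Let $\psi=e^{-i\xi\cdot x}Pe_\xi\in H_0^1(\Omega)$. For $|\eta|>2$ we have $|\eta+\xi|^2-1\geq|\eta|^2/4$. Therefore
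\[
 \|\chi-\psi\|^2+\int_{|\eta|>2}|\eta|^2|\hat\psi|^2d\eta\leq CR .
\]
In particular $\int_{|\eta|>2}|\hat\chi|^2\leq CR$. Lemma \ref{lem:boolean} gives $\int_{|\eta|\leq2}|\eta|^2|\hat\chi|^2\leq CR$. The same bound holds for $\hat\psi$, because $\|\chi-\psi\|^2\leq CR$. Thus $K(1)\leq\|\grad\psi\|^2+\|\chi-\psi\|^2\leq CR$.
\end{proof}

\begin{corollary}\label{cor:order}
For every $\Omega$ and $\la>0$,
\[
 \sup_{\mu\leq\la}|\delta(\mu)|\asymp\Theta(1/\la)\asymp\la^{N/2}K(\la).
\]
Moreover, $\delta(\mu)\geq c\la^{N/2}K(\la)$ on a subset of $(0,\la)$ of measure at least $c\la$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:K}, $\mu^{N/2}K(\mu)$ is nondecreasing. So $|\delta|\leq C\la^{N/2}K(\la)$ on $(0,\la)$. Together with \eqref{eq:average}, this proves both claims about $\delta$.

The upper bound for $\Theta(1/\la)$ follows from \eqref{eq:laplace}, \eqref{eq:pointwise} and $K(\mu)\leq\max\{1,\la/\mu\}K(\la)$. For the lower bound, integrate by parts in \eqref{eq:laplace} and use \eqref{eq:average}:
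\[
 \Theta(1/\la)\geq c\la^{-2}\int_\la^\infty e^{-\mu/\la}\mu^{1+N/2}K(\mu)\,d\mu\geq c\la^{N/2}K(\la).\qedhere
\]
\end{proof}

\subsection{Mean Distance Function Results}\label{sec:mean}

As in \cite{FLL}, for $\nu\in S^{N-1}$ and $x'\in\nu^\perp$ let $[x',\nu]$ be the family of components of $\Omega\cap(x'+\R\nu)$. The triple sum and integral below is the spherical skeletal mean of $\tanh(\sqrt\la\rho_\nu)$ in the sense of that paper. Theorem \ref{thm:2} follows from the next result, \eqref{eq:average} and Corollary \ref{cor:order}.

\begin{theorem}\label{thm:mean}
For every $\Omega$ and $\la>0$,
\begin{align*}
 \la K(\la)&\geq2\sqrt\la\int_{S^{N-1}}\int_{\nu^\perp}\sum_{\ell\in[x',\nu]}\tanh\frac{\sqrt\la\,|\ell|}2\,dx'\,d\sigma(\nu)\\
 &\geq\frac12\int_\Omega\int_{S^{N-1}}\min\{\la,\rho_\nu^{-2}\}\,d\sigma(\nu)\,dx .
\end{align*}
Let $\Omega_\la=\{x\in\Omega:d_\Omega(x)<\la^{-1/2}\}$. Then $K(\la)\leq2|\Omega_\la|$. If $\Omega$ is weakly mean convex, then also $K(\la)\geq\frac15|\Omega_\la|$.
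\end{theorem}

\begin{proof}
Take $\la=1$ and let $\psi\in C_0^\infty(\Omega)$ be real. Following Davies, we restrict to lines. On a chord $\ell$ of length $2a$, solving the Euler--Lagrange equation gives
\[
 \int_\ell\big(|\partial_\nu\psi|^2+|1-\psi|^2\big)\geq2\tanh a .
\]
The integral $\int_\ell\min\{1,\rho_\nu^{-2}\}$ equals $2a$ if $a\leq1$ and $4-2/a$ if $a\geq1$. In both cases it is at most $4\tanh a$. Summing over chords and averaging over $\nu$ proves the first claim.

The upper bound follows by testing \eqref{eq:K} with $\min\{1,d_\Omega\}$. If $-\Delta d_\Omega\geq0$, then $\int\grad d_\Omega\cdot\grad\big(\psi^2(1-d_\Omega)_+\big)\geq0$. Hence $\int_{\Omega_1}\psi^2\leq2\int_{\Omega_1}|\psi||\grad\psi|$, and so $\|\psi\|_{L^2(\Omega_1)}\leq2\|\grad\psi\|$. Consequently
\[
 |\Omega_1|\leq\big(\|\chi-\psi\|+2\|\grad\psi\|\big)^2\leq5\big(\|\chi-\psi\|^2+\|\grad\psi\|^2\big).\qedhere
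\]
\end{proof}

\subsection{Second Terms}\label{sec:second}

To pass from $\Theta$ to $\delta$ we need a Tauberian condition. We show that $\delta$ cannot increase quickly. This amounts to a lower bound for the number of eigenvalues in a short interval.

\begin{lemma}\label{lem:window}
For real $g\in C_0^\infty(\Omega)$ and $0\leq a<b$,
\[
 \sum_{a\leq\la_j<b}\int g^2\varphi_j^2\,dx\geq L_N(b^{N/2}-a^{N/2})\|g\|^2-Cb^{(N-1)/2}\|g\|\,\|\grad g\| .
\]
\end{lemma}

\begin{proof}
By scaling let $b=1$. Put $g_\xi=ge^{i\xi\cdot x}$. By Plancherel's theorem the left side equals
\[
 (2\pi)^{-N}\int\sum_{a\leq\la_j<1}|\gen{\varphi_j,g_\xi}|^2d\xi .
\]
We keep only the $\xi$ with $a<|\xi|^2<1$. For such $\xi$ and $v\in H_0^1(\Omega)$,
\[
 \int\big(\grad g_\xi\cdot\grad\bar v-|\xi|^2g_\xi\bar v\big)dx=\int e^{i\xi\cdot x}\,\grad g\cdot(\grad\bar v-i\xi\bar v)\,dx .
\]
The right side is at most $\sqrt2\,\|\grad g\|\,\|(H+1)^{1/2}v\|$ in modulus. By duality,
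\[
 \sum_j\frac{(\la_j-|\xi|^2)^2}{\la_j+1}|\gen{\varphi_j,g_\xi}|^2\leq2\|\grad g\|^2 .
\]
Let $r(\xi)=\min\{|\xi|^2-a,1-|\xi|^2\}$. If $\la_j\notin[a,1)$, the fraction is at least $r(\xi)^2/3$. Thus
\[
 \sum_{a\leq\la_j<1}|\gen{\varphi_j,g_\xi}|^2\geq\|g\|^2-\min\big\{\|g\|^2,\,6\|\grad g\|^2r(\xi)^{-2}\big\}.
\]
Since $N\geq2$, the image of Lebesgue measure under $\xi\mapsto|\xi|^2$ has bounded density on $(0,1)$. So the integral of the minimum is at most $C\|g\|\,\|\grad g\|$.
\end{proof}

We sum this estimate over a partition of unity. It takes the place of Courant's dyadic decomposition \cite{Co}, but it is built from the functions in \eqref{eq:K} and not from $d_\Omega$.

\begin{proposition}\label{prop:slow}
Let $N-1<D<N$ and suppose $K(\la)\leq M\la^{(D-N)/2}$ for all $\la>0$. If $0<\e\leq1$ and $(1-\e)b\leq a<b$, then
\[
 \delta(b)-\delta(a)\leq C(N,D)\,M\,\e^{D-N+1}\,b^{D/2}.
\]
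\end{proposition}

\begin{proof}
Constants may now depend on $D$. Put $\beta=N-D\in(0,1)$ and $r_j=2^j/(\e\sqrt b)$. Choose $\psi_j\in C_0^\infty(\Omega)$ with $0\leq\psi_j\leq1$ and
\[
 \int_\Omega\big(r_j^2|\grad\psi_j|^2+|1-\psi_j|^2\big)dx\leq2Mr_j^\beta .
\]
Let $\alpha_j=\pi\psi_j/2$ and fix $m$ with $Mr_m^\beta\geq|\Omega|$. For $0\leq j\leq m$ put
\[
 g_j=\sin\alpha_j\prod_{j<i\leq m}\cos\alpha_i .
\]
Then $\sum g_j^2=1-\prod_{i=0}^m\cos^2\alpha_i$. Hence $\sum g_j^2\leq1$ and $\sum\|g_j\|^2\geq|\Omega|-CMr_0^\beta$.

For $j<m$ we have $g_j\leq\chi\cos\alpha_{j+1}$, and $\|g_m\|^2\leq|\Omega|$. So $\|g_j\|^2\leq CMr_j^\beta$ for all $j$. Also
\[
 \|\grad g_j\|\leq\sum_{i\geq j}\|\grad\alpha_i\|\leq CM^{1/2}r_j^{\beta/2-1}.
\]
As $\beta<1$, we get $\sum\|g_j\|\,\|\grad g_j\|\leq CMr_0^{\beta-1}$. Summing Lemma \ref{lem:window} over the $g_j$ gives
\[
 \cN(b)-\cN(a)\geq L_N(b^{N/2}-a^{N/2})|\Omega|-CM\big(\e b^{N/2}r_0^\beta+b^{(N-1)/2}r_0^{\beta-1}\big).
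\]
Both terms in the last bracket equal $\e^{1-\beta}b^{D/2}$.
\end{proof}

\begin{theorem}\label{thm:second}
Let $N-1<D<N$.
\begin{enumerate}[(a)]
\item $\la^{-D/2}\delta(\la)\to A$ as $\la\to\infty$ if and only if $\tau^{D/2}\Theta(\tau)\to A\,\Gamma(1+\frac D2)$ as $\tau\to0$.
\item Suppose $\tau^{D/2}\Theta(\tau)=q(-\log\tau)+o(1)$ as $\tau\to0$, with $q$ bounded and $T$-periodic. Then there is a bounded $T$-periodic function $G$, with one-sided limits everywhere, such that
\begin{equation}\label{eq:G}
 G(s+)\leq\liminf\la^{-D/2}\delta(\la)\leq\limsup\la^{-D/2}\delta(\la)\leq G(s-)
\end{equation}
along every sequence $\la\to\infty$ with $\log\la\to s$ modulo $T$. The Fourier coefficients of $q$ and $G$ satisfy $q_j=\Gamma(1+\frac D2+\frac{2\pi ij}T)\,G_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Constants may now depend on $\Omega$ and $D$. Put
\[
 f(s)=e^{-Ds/2}\delta(e^s),\qquad\gamma(v)=\exp\big((1+\tfrac D2)v-e^v\big).
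\]
Then $\int\gamma(v)e^{i\zeta v}dv=\Gamma(1+\frac D2+i\zeta)\neq0$, and \eqref{eq:laplace} becomes
\begin{equation}\label{eq:conv}
 e^{-Ds/2}\Theta(e^{-s})=\int\gamma(v)f(s+v)\,dv .
\end{equation}

We begin with (b). By Corollary \ref{cor:order} and $K\leq|\Omega|$, the hypothesis gives $K(\la)\leq M\la^{(D-N)/2}$ for some $M$ and all $\la>0$. So $f$ is bounded, by \eqref{eq:pointwise}. With $\vartheta=D-N+1$, Proposition \ref{prop:slow} gives
\begin{equation}\label{eq:slow}
 f(s+\e)-f(s)\leq C\e^\vartheta,\qquad s\in\R,\quad0<\e\leq1 .
\end{equation}

By \eqref{eq:conv}, every weak-$*$ limit point $G\in L^\infty(\R)$ of the sequence $f(\cdot+mT)$, $m\to\infty$, satisfies $\int\gamma(v)G(s+v)\,dv=q(s)$. By Lemma \ref{lem:wiener} there is only one such function. Hence the whole sequence converges, $G$ is $T$-periodic, and its Fourier coefficients are as stated.

Let $s_m\to s$. Averaging \eqref{eq:slow} to the right and to the left of $s_m+mT$ gives
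\begin{equation}\label{eq:sandwich}
\begin{aligned}
 \liminf_m f(s_m+mT)&\geq\frac1\e\int_s^{s+\e}G-C\e^\vartheta,\\
 \limsup_m f(s_m+mT)&\leq\frac1\e\int_{s-\e}^sG+C\e^\vartheta .
\end{aligned}
\end{equation}
The same holds with $m$ replaced by any sequence of integers tending to infinity. In particular $f(s+mT)\to G(s)$ at Lebesgue points of $G$. So we may take $G(s)=\limsup_mf(s+mT)$ for all $s$. This representative is bounded and satisfies \eqref{eq:slow}, so it has one-sided limits everywhere. Letting $\e\to0$ in \eqref{eq:sandwich} proves \eqref{eq:G}.

In (a), the ``if'' part is the case of constant $q$, where $G$ is constant. The ``only if'' part follows from \eqref{eq:conv} by dominated convergence.
\end{proof}

\subsection{Self-Similar Drums}\label{sec:drums}

Let $S_1,\dots,S_m$ be similarities of $\R^N$ with ratios $r_i\in(0,1)$ and attractor $F$. Define $D$ by $\sum r_i^D=1$, and assume $N-1<D<N$. Put $\ell_i=\log r_i^{-2}$. The \emph{lattice case} is the one in which the $\ell_i$ generate a discrete group $T\mathbb Z$. Otherwise we are in the \emph{nonlattice case}.

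We say that a bounded open set $V$ is \emph{assembled from} pairwise disjoint open subsets $V_1,\dots,V_l$ if the boundary of $V\setminus\bigcup V_i$ has upper Minkowski dimension less than $D$. The sets $V_i$ need not be unions of components of $V$. Let $U$ be a nonempty bounded open set assembled from $S_1U,\dots,S_mU$. A \emph{self-similar drum} is a bounded open set $\Omega$ assembled from similar copies $R_1U,\dots,R_lU$, $l\geq1$, such that $\Omega\cap R_jF=\emptyset$ for all $j$.

\begin{example}
Let $0<a\leq1/3$. Replace the middle portion, of relative length $a$, of a segment by the other two sides of an equilateral triangle, and iterate. The limit curve $F$ has ratios $\frac{1-a}2,a,a,\frac{1-a}2$. The open region $U$ between $F$ and the segment consists of a triangle, parts of its sides, and four copies of $U$. The snowflake $\Omega$ consists of a triangle, parts of its sides, and three copies of $U$. So $\Omega$ is a self-similar drum. It is nonlattice when $\log a/\log\frac{1-a}2$ is irrational, which holds for all but countably many $a$. The triadic snowflake, $a=1/3$, is lattice with $T=\log9$.
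\end{example}

\begin{theorem}\label{thm:drums}
Let $\Omega$ be a self-similar drum. In the nonlattice case $\la^{-D/2}\delta(\la)$ tends to a positive finite limit. In the lattice case \eqref{eq:G} holds with a bounded $T$-periodic function $G$ of positive mean which has one-sided limits everywhere.
\end{theorem}

\begin{proof}
The renewal argument for the heat trace follows \cite{FLV,LV}. Constants may depend on the drum.

Let $V$ be assembled from $V_1,\dots,V_l$. Let $V_0$ and $Y$ be the interior and the boundary of $V\setminus\bigcup_{i\geq1}V_i$. Choose $D'<D$ larger than the upper Minkowski dimension of $Y$. Then $|Y|=0$, $\partial V_0\subset Y$, and $V\setminus Y\subset\bigcup_{i\geq0}V_i$. Apply Lemma \ref{lem:kac}, with $\rho=\dist(x,Y)$, to the pairs $\bigcup_{i\geq0}V_i\subset V$ and $V_0\subset\R^N$. As $\tau\to0$ we obtain
\begin{equation}\label{eq:split}
 \Big|\Theta_V(\tau)-\sum_{i=1}^l\Theta_{V_i}(\tau)\Big|\leq C\tau^{-N/2}\int_Ve^{-\dist(x,Y)^2/(N\tau)}dx=O(\tau^{-D'/2}).
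\end{equation}

Let $h(s)=e^{-Ds/2}\Theta_U(e^{-s})$. Since $0\leq\Theta_U(\tau)\leq C\tau^{-N/2}$ and $D<N$, the function $h$ decays exponentially as $s\to-\infty$. By \eqref{eq:split} and \eqref{eq:scaling}, $h(s)-\sum r_i^Dh(s-\ell_i)$ also decays exponentially as $s\to+\infty$. So Lemma \ref{lem:renewal} applies to $h$. Using \eqref{eq:split} for $V=\Omega$, we find
\[
 \tau^{D/2}\Theta_\Omega(\tau)=q(-\log\tau)+o(1),
\]
where $q$ is constant in the nonlattice case, and bounded and $T$-periodic in the lattice case. By Theorem \ref{thm:second} it remains to show that $\inf q>0$. By Corollary \ref{cor:order} it suffices to prove $K_\Omega(\rho^{-2})\geq c\rho^{N-D}$ for $0<\rho<1$.

We may assume that $R_1$ is the identity. Fix a ball $B\supset\overline U\supset F$. The open set condition holds with $U$, so $F$ has Hausdorff dimension $D$ \cite{Hu}. As $D>N-2$, the set $F$ has positive capacity. Hence $\int_B|\psi|^2\leq C\int_B|\grad\psi|^2$ for smooth $\psi$ vanishing near $F$ \cite{Ma}. For such $\psi$,
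\begin{equation}\label{eq:cell}
 |U|\leq2\int_U|1-\psi|^2dx+C\int_B|\grad\psi|^2dx .
\end{equation}

Consider the compositions $S_w$ of the $S_i$ whose ratio $r_w$ is at most $\rho$ for the first time. Then $r_w>\rho\min r_i$ and $\sum r_w^D=1$, so there are at least $\rho^{-D}$ of them. The sets $S_wU\subset\Omega$ are disjoint and have volume comparable to $\rho^N$, so the balls $S_wB$ have bounded overlap. Any $\psi\in C_0^\infty(\Omega)$ vanishes near $S_wF\subset F$. Applying \eqref{eq:cell} to $\psi\circ S_w$ and summing over $w$ gives
\[
 \rho^{N-D}\leq C\int_\Omega\big(|1-\psi|^2+\rho^2|\grad\psi|^2\big)dx .
\]
This is the required bound.
\end{proof}

A function with one-sided limits everywhere has at most countably many discontinuities, so Theorem \ref{thm:4} follows. For lattice snowflakes, the theorem of Tang and Wang \cite{TW} shows in addition that $G\geq0$.

\end{document}
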